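\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\fr}{\penalty-20\null\hfill$\blacksquare$}
\newcommand{\XX}{\mathsf X}
\newcommand{\Xr}{\XX_{\rm reg}}
\newcommand{\Xe}{\XX_{\rm edge}}
\newcommand{\dist}{\mathsf d}
\newcommand{\mass}{\mathsf m}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathc\al F}
\renewcommand{\FF}{\mathcal F}
\newcommand{\Rm}{\mathbf{Rm}}
\newcommand{\Sc}{\mathbf{Scal}}
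\newcommand{\bR}{\mathbf R}
\newcommand{\bK}{\mathbf K}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sym}{sym}

\begin{document}
\title{The curvature tensor of an Alexandrov space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Does a space with curvature bounded from below have a curvature tensor? The answer is classical for surfaces and polyhedra, and Lebedeva and Petrunin found such a tensor on noncollapsed limits of Riemannian manifolds.

We prove that every finite dimensional Alexandrov space without boundary has one. It is an intrinsically defined tensor valued Radon measure, it satisfies the lower curvature bound and a dimensional mass estimate, and it is weakly continuous under noncollapsed Gromov--Hausdorff convergence.

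We also determine the limits under collapse. The scalar curvature survives only on a limit of codimension two or on the boundary of a limit of codimension one, and there its density is an integer multiple of $4\pi$.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The goal of this paper is to construct the Riemann tensor of an Alexandrov space. We start from \cite{BG22}, where Brena and Gigli give a meaning to measures acting on sections of a bundle over a nonsmooth space, with the aim of connecting Perelman's DC calculus to the tensor calculus of RCD spaces. On an Alexandrov space, the first object one would like to see as a measure of this kind is the curvature. This is understood in three cases:
\begin{itemize}
\item[A)] On surfaces, by Alexandrov's theory \cite{Ale06}.
\item[B)] On polyhedral spaces, where it is given by the angle deficits along faces of codimension two, see \cite{CMS84}.
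\item[C)] On noncollapsed limits of Riemannian manifolds with a lower sectional curvature bound. The curvature tensors of the manifolds are bounded in $L^1$ by a theorem of Petrunin \cite{Pet09}, and Lebedeva and Petrunin \cite{LP24} proved that they converge.
\end{itemize}
Many Alexandrov spaces are not of these types, and in case C) the tensor is described only through the approximation.

Neither of the two calculi produces the tensor directly. In a DC chart \cite{Per94,AB18} the Christoffel symbols are measures, so the quadratic terms in the usual formula are undefined. Gigli's distributional tensor \cite{Gig19} characterizes Alexandrov spaces \cite{OAI26} and has a polar decomposition \cite{BG23}, but it does not charge sets of zero capacity. It therefore vanishes on a polyhedral surface and cannot be continuous. The existence of a locally finite scalar curvature measure on every Alexandrov space, consistent with C), is \cite[Conjecture 1.10]{Li26}. In that paper N.~Li bounds the scalar curvature integral for spaces that are smooth away from their quantitative singular set.

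Let $\XX$ be an $n$-dimensional Alexandrov space and $\mass=\HH^n$. Let $L_y$ be the Euclidean factor of the tangent cone at $y$. We write $\Xr$ for the set where $\dim L_y=n$, and $\Xe$ for the set where the tangent cone is the product of $\RR^{n-2}$ and a flat cone of angle $\alpha(y)<2\pi$. As in \cite{LP24}, we use the Hodge star to regard a curvature tensor as a symmetric bilinear form on $(n-2)$-vectors. Then sectional curvatures are its values on simple unit $(n-2)$-vectors, and the scalar curvature is twice its trace. By a \emph{tensor measure} we mean a product $q\mu$, where $\mu$ is a Borel measure concentrated on $\Xr\cup\Xe$ and $q_y$ is a Borel field of such forms on $\Lambda^{n-2}L_y$.

Our \emph{test functions} are the averages
\[
F_\rho=\int{\rm md}_\kappa(\dist(p,\cdot))\,d\rho(p).
\]
Here $\rho\ll\mass$ is a compactly supported probability measure, and ${\rm md}_\kappa''+\kappa\,{\rm md}_\kappa=1$ with ${\rm md}_\kappa(0)={\rm md}_\kappa'(0)=0$. The differential of $F_\rho$ is linear on $L_y$ for every $y$. Hence an $(n-2)$-tuple $F$ of test functions defines $dF=dF_1\wedge\dots\wedge dF_{n-2}\in\Lambda^{n-2}L_y$.

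\begin{thma}\label{A}
Let $n\ge3$. Every complete $n$-dimensional Alexandrov space $\XX$ with curvature $\ge\kappa$ and without boundary carries a tensor measure $\Rm$, determined locally by the distance, with the following properties. We put $\Sc=2\tr\Rm$.
\begin{enumerate}[label=\roman*)]
\item On open sets where $\XX$ is a $C^2$ Riemannian manifold, $\Rm$ is the curvature tensor times the volume.
\item On $\Xe$ we have $\Rm=(2\pi-\alpha)\,e\otimes e\;\HH^{n-2}$, where $e_y$ is a unit vector of $\Lambda^{n-2}L_y$.
\item On $\Xr$ the values of $\Rm$ are algebraic curvature tensors, and $\Rm-\kappa I\mass$ has nonnegative sectional curvature. Here $I$ is the tensor of the unit sphere.
\item $|\Rm|(B_r(y))\le C(n)r^{n-2}$ whenever $|\kappa|r^2\le1$.
\item Let such spaces $\XX_i$ converge to $\XX$ without collapse. Let $F_i,F_i'$ be tuples of test functions whose defining measures have uniformly bounded supports and converge to those of $F,F'$. Then, weakly as measures,
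\[
\Rm_i(dF_i,dF_i')\rightharpoonup\Rm(dF,dF')\qquad\text{and}\qquad\Sc_i\rightharpoonup\Sc.
\]
\end{enumerate}
\end{thma}

This proves Li's conjecture for spaces without boundary, and it does so for the whole tensor. A space with boundary can be replaced by its double. Continuity fails under collapse, as the product of a fixed manifold and a small round $2$-sphere shows. Our second result describes the failure. To our knowledge it is new even for Riemannian manifolds.

\begin{thma}\label{B}
Let spaces $\XX_i$ as above converge to $\XX$, with $\dim\XX<n$. Then every weak limit point of the measures $\Sc_i$ is
\begin{enumerate}[label=\roman*)]
\item zero, if $\dim\XX\le n-3$;
\item $4\pi k\,\HH^{n-2}$ with a constant $k\in\{0,1,2\}$, if $\dim\XX=n-2$;
\item $4\pi\HH^{n-2}$ restricted to a Borel subset of $\partial\XX$, if $\dim\XX=n-1$.
\end{enumerate}
\end{thma}

This is the behaviour of the total scalar curvature predicted by Alesker's conjectures \cite{Als18}. We do not prove that the integers are the Euler characteristics of the fibres of the collapse, and we do not compare $\Rm$ with Gigli's tensor.

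The paper has two parts. The first deals with balls close to Euclidean ones, the second with balls that almost split off $\RR^{n-2}$.

\subsection*{Near regular points} We linearize the curvature in charts of a small size $s$, and show that the resulting tensor $\bR_s$ is almost conserved as $s\to0$. To this end we build a smooth metric whose curvature is close to $\bR_s$. It has no lower curvature bound, but squared distances stay semiconcave up to errors that are small \emph{relative to the curvature}. This is enough to control the quadratic terms by Bochner's formula, applied to a semiconcave function with small gradient. That use of Bochner's formula comes from \cite{Pet09,LP24}.

\subsection*{Near edges} Curvature can concentrate on an edge through unboundedly many scales. We prove that, in the presence of an $(n-2)$-strainer, $\Rm$ is essentially the Gauss curvature of the fibres. The latter is a divergence, so it can be summed over all the intermediate scales at once. What is left is treated by induction on the cone angle. The decomposition is modelled on the neck regions of \cite{CJN21}, and in the collapsed case on the rescaling argument of \cite{SY00}.

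\section{The theory near regular points}

\subsection{Some useful knowledge}

By a \emph{space} we mean an Alexandrov space as in Theorem \ref{A}. Convergence is in the pointed Gromov--Hausdorff sense, and the bounds $\kappa_i$ may vary provided they converge. We write $a\lesssim b$ if $a\le Cb$ with $C=C(n)$. The symbol $\Psi(\delta)$ stands for a function of $\delta$ and $n$ that tends to $0$ with $\delta$. We assume familiarity with \cite{BGP92,Pet07}.

Let $V_\kappa(r)$ be the volume of the model ball, and put
\[
\theta(y,r)=1-\mass(B_r(y))/V_\kappa(r),\qquad\theta(y)=\lim_{r\to0}\theta(y,r),\qquad S=\XX\setminus\Xr .
\]
The function $\theta(y,r)$ is nondecreasing in $r$ and continuous under convergence of spaces. Moreover $S=\{\theta>0\}$, and $2\pi\theta=2\pi-\alpha$ on $\Xe$. We use the following facts.
\begin{enumerate}[label=(F\arabic*)]
\item A noncollapsed limit of spaces has no boundary \cite{Kap07}. If $y$ has an $(n-1,\eps)$-strainer, then $\theta(y)\le\Psi(\eps)$, and $S\setminus\Xe$ has dimension at most $n-3$ \cite{BGP92}.
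\item A point with an $(n-2,\eps)$-strainer, $\eps\le\eps(n)$, has a neighbourhood homeomorphic to $\RR^n$ in which the strainer map is a linear projection. This is Perelman's fibration theorem in the absence of boundary, see \cite{Kap07}.
\item The closed sets $\{\theta\ge\eps\}$ are $(n-2)$-rectifiable with locally finite $\HH^{n-2}$ measure. For $\kappa\ge-1$ and $t\le1$, consider the points $y$ of a unit ball such that $B_t(y)$ is not $\eps t$-close to a ball in a space that splits off $\RR^{n-2}$. They are covered by $C(n,\eps)t^{3-n}$ balls of radius $t$ \cite{LN20}.
\item A complete nonnegatively curved surface $\Sigma$ without boundary is a limit of smooth ones, and their curvature measures converge to its curvature measure $K_\Sigma$ \cite{Ale06,Ric18}.
\end{enumerate}
Let $m$ be a signed measure with $|m|(B_r)\le Cr^{n-2}$ for small balls. By (F1), (F3) and the density theorem \cite{Kir94}, the restriction of $m$ to $S$ is $f\HH^{n-2}|_{\Xe}$. For $\HH^{n-2}$-a.e.\ $y\in\Xe$ the density is given by
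\begin{equation}\label{dens}
\lim_{r\to0}r^{2-n}\int\phi(\dist(y,\cdot)/r)\,dm=f(y)\int_{\RR^{n-2}}\phi(|\xi|)\,d\xi\qquad\forall\phi\in C_c([0,\infty)).
\end{equation}

The next lemma is standard, compare \cite{LP24}.

\begin{lem}\label{C1}
Let $\XX_i\to\XX$, $y_i\to y$, and let $f_i\to f$ be uniformly Lipschitz and semiconcave. Let $\xi\in L_y$ be a unit vector with $d_yf(-\xi)=-d_yf(\xi)$. Take two points at distance $\ell$ from $y$ whose directions tend to $\pm\xi$ as $\ell\to0$. Let $\xi_i^\pm$ be directions from $y_i$ to approximations of these points. Then $df_i(\xi_i^\pm)$ and $\langle\nabla f_i,\xi_i^\pm\rangle$ tend to $\pm d_yf(\xi)$ as $i\to\infty$ and then $\ell\to0$.
\end{lem}
\begin{proof}
Semiconcavity gives $\langle\nabla f_i,\xi_i^\pm\rangle\ge df_i(\xi_i^\pm)\ge\pm d_yf(\xi)-o(1)$. The sum of the two scalar products is $o(1)$, because the angle between $\xi_i^+$ and $\xi_i^-$ tends to $\pi$.
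\end{proof}

In particular the differentials of test functions \emph{converge continuously} at regular points, that is, along every sequence $y_i\to y\in\Xr$. The same argument applies near any point $y$ with $\theta(y)$ small. It shows that, in the coordinates of a short strainer, $dF_\rho$ oscillates by at most $\Psi(\theta(y))\sup_{p\in\supp\rho}\dist(p,y)+o(1)$.

\medskip

Fix a large $\Lambda=\Lambda(n)$. We call the pair $(y,r)$ \emph{$\delta$-flat} if $\theta(y,\Lambda^3r)+|\kappa|r^2<\delta$. We always assume $\delta\le\delta_0(n)$, and in this section $\Psi=\Psi(\delta)$. For such a pair $B_{\Lambda^3r/2}(y)$ is $\Psi r$-close to a Euclidean ball. Hence $(y',r')$ is $\Psi$-flat for $y'\in B_{\Lambda^2r}(y)$ and $r'\le r/4$.

Let $a_0,\dots,a_n\in\RR^n$ be the vertices of a regular simplex with inscribed ball $B_{10r}(0)$, and let $p_m$ be corresponding points of $\XX$. Let $F_m$ be the test function given by the normalized volume of $B_r(p_m)$. There are $A_m,b\in\RR^n$ with $\sum A_m=0$ and $\sum A_m|x-a_m|^2/2+b=x$. The \emph{standard chart} at $(y,r)$ is
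\[
v=\sum_mA_mF_m+b\qquad\text{on }B_{5r}(y).
\]
By Lemma \ref{C1} and compactness, $v$ is $(1+\Psi)$-bi-Lipschitz and its image contains $B_{4r}(0)$. In this chart the metric tensor $g$ and the functions $F_m$ satisfy
\begin{equation}\label{chart}
|g-\Id|\le\Psi,\qquad|\partial F_m-(v-a_m)|\le\Psi r.
\end{equation}
We compose $v$ with a linear map close to the identity, so that the mean of $g$ is $\Id$. A standard chart of a limit space is a limit of standard charts, for a slightly larger $\delta$.

If $v,v'$ are standard charts at scales $r\ge r'$, then
\begin{equation}\label{const}
D(v\circ v'^{-1})\text{ is $\Psi$-close to a constant orthogonal matrix, uniformly in }r'/r.
\end{equation}
For $r/r'$ bounded this follows from Lemma \ref{C1}. If $r'/r\to0$ and $\delta\to0$, the blow-ups of the $F_m$ at scale $r'$ are concave. By \eqref{chart} a positive combination of them is constant. So they are affine, and Lemma \ref{C1} applies again.

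Standard charts cover the open set $\XX^*=\{\theta<\delta_0\}$. Let $\mathcal B$ be the class of functions that are locally bounded and BV in these charts and continuous on $\Xr$. By \cite{OS94,Per94}, see also \cite{AB18}, the tensor $g$ and the differentials of test functions are in $\mathcal B$, and $g$ induces the distance and the volume. Since $\HH^{n-1}(S)=0$, functions in $\mathcal B$ have no jumps, their derivatives do not charge $S$, and the Leibniz and chain rules hold. Thus the Christoffel symbols $\Gamma$ are measures, and $\Hess F=\partial^2F-\Gamma\,\partial F$ is a tensor valued measure. In a chart $v$ we have $\Gamma^k=-\Hess v^k$.

We prove in the Appendix that a $\lambda$-concave test function satisfies $\Hess F\le\lambda g$. Let $f_1,\dots,f_l$ be $\lambda$-concave positive multiples of test functions, with $\lambda\ge0$ and $l\le2n$, and assume $|\nabla\sum f_k|\le L$ on $B_{2t}$. Testing the trace against a cut-off function gives
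\begin{equation}\label{morrey}
\sum_k|\Hess f_k|(B_t\cap\XX^*)\lesssim(L/t+\lambda)\,\mass(B_{2t}).
\end{equation}
The set $\XX\setminus\XX^*$ is closed and $\HH^{n-1}$-null, so it does not affect the integration by parts.

We shall pass to the limit as follows. Let $a_i,b_i$ be uniformly bounded and converge continuously at regular points to $a,b$. Suppose that the $b_i$ are bounded in BV and that no weak limit of $|\partial b_i|$ charges $S$. Then
\begin{equation}\label{weak}
a_i\,\partial b_i\rightharpoonup a\,\partial b.
\end{equation}
By \eqref{morrey}, this applies to the metric tensors and to the differentials of test functions along a noncollapsing sequence.

\subsection{Linearized curvature}

Put $\nu_\rho=(1-\kappa F_\rho)g-\Hess F_\rho\ge0$. We measure the curvature of a flat pair $(y,r)$ by
\[
D(y,r)=r^{-n}\tr\nu_\rho(B_{\Lambda r}(y))+|\kappa|r^2,\qquad\rho\text{ the normalized volume of }B_{\Lambda r}(y).
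\]
Since $\nu_\rho$ is linear in $\rho$, we have $D(y',r')\le C(n,r/r')D(y,r)$ if $B_{\Lambda r'}(y')\subseteq B_{\Lambda r}(y)$. By \eqref{weak}, $\limsup D(y_i,r)\lesssim D(y,2r)$ along converging sequences. In particular $D(y,r)\le\Psi$. In a standard chart at $(y,r)$, the identity $\Gamma=-\Hess v$ and Poincar\'e's inequality give
\begin{equation}\label{BV}
r^{-n}\|g-\Id\|_{L^1}+r^{1-n}\|\partial g\|_{\rm TV}\lesssim D(y,r).
\end{equation}
For a symmetric tensor $h$ on an open subset of $\RR^n$, define the distribution
\[
R(h)_{ijkl}=\tfrac12\big(\partial_{jk}h_{il}+\partial_{il}h_{jk}-\partial_{ik}h_{jl}-\partial_{jl}h_{ik}\big).
\]
It vanishes on symmetric gradients. The curvature of a smooth metric is
\begin{equation}\label{Rm}
{\rm Rm}(g)_{ijkl}=R(g)_{ijkl}+g_{ab}\big(\Gamma^a_{jk}\Gamma^b_{il}-\Gamma^a_{ik}\Gamma^b_{jl}\big).
\end{equation}

\begin{lem}\label{trans}
Let $v,v'$ be two charts on a ball of radius comparable to $1$, satisfying \eqref{const}. Assume that $g-\Id$ and $g'-\Id$ are bounded by $\Psi$ uniformly and by $\eps$ in BV. Then, after a rigid motion, $v'\circ v^{-1}={\rm id}+w$ with
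\[
\|w\|_{W^{1,\infty}}\le\Psi,\qquad\|w\|_{W^{1,1}}\lesssim\eps,\qquad\|g-g'-2\sym Dw\|_{L^1}\le\Psi\eps
\]
on a slightly smaller ball.
\end{lem}
\begin{proof}
The measure $\partial^2v'=\Hess v'+\Gamma\,\partial v'$ has mass $\lesssim\eps$. So $Dv'$ is $C\eps$-close in $L^1$ to its mean, and the mean is $C\eps$-close to an orthogonal matrix. This gives the first two bounds. For the third, expand $g=({\rm id}+w)^*g'$ and use $\|g'\circ({\rm id}+w)-g'\|_{L^1}\lesssim\|w\|_\infty\|\partial g'\|_{\rm TV}$.
\end{proof}

\begin{lem}\label{lin}
Consider $(1+o(1))$-bi-Lipschitz charts of spaces $\XX_i$ onto the unit ball, with $\kappa_i\to0$. Assume that in these charts the differentials of test functions belong to $\mathcal B$ and converge locally uniformly to the Euclidean ones. Suppose that, for some $\eps_i>0$, the tensors $h_i=(g_i-\Id)/\eps_i$ are bounded in BV and converge to $h$ in $L^1$, and that $\kappa_i/\eps_i\to\bar\kappa$.

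Then $R^+=R(h)-\bar\kappa I$ is a measure with nonnegative sectional curvature. Moreover, if $B_{2t}$ is compactly contained in the unit ball and $\rho_i$ is the normalized volume of $B_t$, then
\[
\limsup_i\eps_i^{-1}\tr\nu_{\rho_i}(B_t)\lesssim t^2\tr R^+(B_{2t}).
\]
\end{lem}
\begin{proof}
Let $z=x-p$, and let $\gamma:[0,1]\to\XX_i$ be a geodesic from $p$ to $x$, read in the chart. Comparing its energy with that of the segment, we get for a.e.\ $(p,x)$
\[
\int_0^1h_i(\gamma_\tau)(\dot\gamma,\dot\gamma)\,d\tau\le\frac{\dist^2(p,x)-|z|^2}{\eps_i}\le\int_0^1h_i(p+\tau z)(z,z)\,d\tau .
\]
We have $\int|\dot\gamma-z|^2=\int|\dot\gamma|^2-|z|^2\to0$. By volume comparison, the map $(p,x)\mapsto\gamma_\tau$ sends Lebesgue measure to a measure with uniformly bounded density. Approximating $h$ in $L^1$ by continuous tensors, we see that both bounds converge to $\int_0^1h(p+\tau z)(z,z)\,d\tau$ in $L^1_{\rm loc}(dp\,dx)$.

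Fix a smooth density $\rho$ and write $\nu_\rho=(1-\kappa_iF_\rho)g_i-\partial^2F_\rho+\Gamma_i\,\partial F_\rho$. It follows that $\nu_\rho/\eps_i$ converges in distributions to $\int N_p\,d\rho(p)$. Here $N_p(x)$ is a nonnegative distribution in $(p,x)$. It depends linearly and continuously on $(h,\bar\kappa)\in L^1\times\RR$, and this dependence commutes with translations. For smooth $h$, the linearized Riccati equation reads $z\cdot\partial N_p+N_p=R^+(\cdot,z,\cdot,z)$. Thus
\[
N_p(x)=\int_0^1\tau^2R^+(p+\tau z)(\cdot,z,\cdot,z)\,d\tau ,
\]
and by density this holds for every $h$. Mollifying $h$ and letting $z\to0$, we find that $R^+$ has nonnegative sectional curvature. Hence it is a measure, and $|R^+|\lesssim\tr R^+$. The last claim follows by integrating the formula.
\end{proof}

Fix a radial mollifier $J_s$ which is positive exactly on $B_s(0)$, and a maximal $s$-separated set $\{y_j\}$. Whenever $(y_j,s)$ is flat, choose a standard chart $v_j$ at this pair, with $\delta$ nearly minimal. Let $g_j$ be its metric. For a point $y$ with nearest net point $y_j$, put
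\begin{equation}\label{Rs}
\bR_s(y)=v_j^*\big(R(g_j)*J_s\big)(y),\qquad\mu_s(y)=s^{-2}D(y,2s).
\end{equation}
We use the same symbols for the measures $\bR_s\mass$ and $\mu_s\mass$. Where the pairs involved are $\delta$-flat, we have
\begin{equation}\label{pos}
|\bR_s|\lesssim\mu_s,\qquad\sec\bR_s\ge\kappa-\Psi\mu_s,\qquad\mu_{s/\Lambda^2}\le C_1\tr\bR_s+C_2|\kappa|+\Psi\mu_s.
\end{equation}
The first bound is \eqref{BV}. The other two follow by contradiction from Lemma \ref{lin}, applied at scale $s$ with $\eps_i=D(y,2s)$.

\begin{ex}\label{cone}
Consider the product of $\RR^{n-2}$ and a flat cone of angle $2\pi(1-\vartheta)$, with $\vartheta\to0$. Identify the cone with the plane by polar coordinates $(b,\varphi)$. Then $(g-\Id)/\vartheta\to h=-2b^2d\varphi^2$. Since $\tr h$ is constant and $\dive\dive(db^2)=2\pi\delta_0$ in the plane, $R(h)$ equals $2\pi\,e\otimes e\,\HH^{n-2}$ on the axis.

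Take a standard chart centred on the axis. Lemmas \ref{lin} and \ref{trans} give $D\lesssim\vartheta$ and, in distributions,
\[
R(g)=2\pi\vartheta\,e\otimes e\,\HH^{n-2}|_{\rm axis}+o(\vartheta).
\]
\fr
\end{ex}

\subsection{Conservation of curvature across scales}

\begin{lem}[Smoothing]\label{smooth}
Let $x$ be a standard chart at a $\delta$-flat pair $(o,1)$, with metric $g$, and let $s\le1/\Lambda$. There are a smooth metric $\tilde g$ on $B_3(0)$ and a linear map $f\mapsto\tilde f$ from Lipschitz to smooth functions, with $\tilde1=1$ and $\tilde x={\rm id}$, such that:
\begin{enumerate}[label=\roman*)]
\item $|\tilde g-\Id|\le\Psi$, $\ |{\rm Rm}(\tilde g)-\bR_s|\le\Psi\mu_s$, and $\|\tilde g-g\|_{L^1}\lesssim sD(o,1)+s^2\mu_s(B_5(o))$.
\item Let $f$ be a $\lambda$-concave positive multiple of a test function, with $|\lambda|+{\rm Lip}f\lesssim1$. Then
\[
\Hess_{\tilde g}\tilde f=\lambda\tilde g-N+E,\qquad N\ge0,\quad|N|\lesssim s^{-n}\tr(\lambda g-\Hess f)(B_{2s}(\cdot)),\quad|E|\lesssim s\mu_s.
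\]
\item As $s\to0$, $\tilde g\to g$ and $d\tilde f\to df$ continuously at regular points.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{const}, the map $P_j=(x\circ v_j^{-1})*J_s$ is $\Psi$-close to a rigid motion on $B_{3s}(0)$, in $C^5$ at scale $s$. Take a smooth partition of unity $\psi_j$ at scale $s$, subordinate to the balls $B_{2s}(x(y_j))$. Put
\[
\tilde g=\sum_j\psi_j\,(P_j^{-1})^*(g_j*J_s),\qquad\tilde f=\sum_j\psi_j\,\big((f\circ v_j^{-1})*J_s\big)\circ P_j^{-1}.
\]
We compare two terms $j,k$ near a common point. Rescale $s$ to $1$, and let $D=s^2\mu_s$ at that point. By Lemma \ref{trans} we may assume $v_k\circ v_j^{-1}={\rm id}+w$ with $\|w\|_{W^{1,1}}\lesssim D$. Put $\bar w=w*J_1$, and let $M$ be the constant matrix close to $D(x\circ v_k^{-1})$. Then
\[
x\circ v_j^{-1}=x\circ v_k^{-1}+Mw+O(\Psi|w|).
\]
Mollifying gives $P_k^{-1}\circ P_j={\rm id}+\bar w+O(\Psi D)$ in $C^3$. By the last bound of Lemma \ref{trans},
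\[
(P_k^{-1}\circ P_j)^*(g_k*J_1)=g_k*J_1+2\sym D\bar w+O(\Psi D)=g_j*J_1+O(\Psi D)\qquad\text{in }C^2 .
\]
So in the coordinates $P_j^{-1}$ we have, in $C^2$,
\[
\tilde g=g_j*J_1+O(\Psi D)=\Id+O(D),\qquad\tilde f=(f\circ v_j^{-1})*J_1+O(D\,{\rm Lip}f).
\]
The curvature bound now follows from \eqref{Rm} and $D\le\Psi$. Item ii) follows by mollifying the identity $\partial^2f=\Hess f+\Gamma_j\,\partial f$, with $N=(\lambda g_j-\Hess f)*J_s$.

Finally, in mean over a ball of radius $s$, the difference $\tilde g-g$ is controlled by $D$ and the mean oscillation of $D(x\circ v_j^{-1})$. Since $|\partial^2(x\circ v_j^{-1})|\lesssim|\Hess x|+|\Gamma_j|$, summation gives the $L^1$ bound. Near a regular point all oscillations tend to zero uniformly, which gives iii).
\end{proof}

For symmetric matrices put $\sigma(A,B)=\tr A\tr B-\langle A,B\rangle$ and $\sigma(A)=\sigma(A,A)$. If $A,B\ge0$, their Kulkarni--Nomizu product is a nonnegative form on bivectors. Its norm is therefore $\lesssim\sigma(A,B)$, and in particular $\sigma(A,B)\ge0$. We use Bochner's formula on a smooth manifold in the form
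\begin{equation}\label{boch}
\dive W(f)=\Ric(\nabla f,\nabla f)-\sigma(\Hess f),\qquad W(f)=\nabla_{\nabla f}\nabla f-\Delta f\,\nabla f .
\end{equation}
We write $\|\phi\|_r=\sum_{k\le2}r^k\|\partial^k\phi\|_\infty$.

\begin{prop}[Conservation]\label{cons}
Let $g$ be the metric of a standard chart at a $\delta$-flat pair $(o,r)$, and let $s\le r/\Lambda$. Then $\mu_s(B_5(o,r))\lesssim D(o,r)r^{n-2}$, where $B_5(o,r)=B_{5r}(o)$. Moreover, for every $\phi\in C^2_c(B_{2r}(0))$,
\[
\Big|\int\phi\,d\bR_s-\langle R(g),\phi\rangle\Big|\le(\Psi+Cs/r)\,D(o,r)\,r^{n-2}\|\phi\|_r .
\]
\end{prop}
\begin{proof}
We take $r=1$, and put $M=D(o,1)+\mu_s(B_5(o))$ and $\Psi'=\Psi+Cs$.

\textsc{Step 1}. We prove that
\begin{equation}\label{step1}
\Big|\int\phi\,d\bR_s-\langle R(g),\phi\rangle\Big|\lesssim\Psi'M\|\phi\|_1 .
\end{equation}
Apply Lemma \ref{smooth} to the functions $F_m$ defining the chart, with $\lambda=1+C|\kappa|$. This gives tensors $N_m,E_m$, and the Christoffel symbols of $\tilde g$ are $\sum_mA_m(N_m-E_m)$.

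At each point some positive combination of the $F_m$ has gradient at most $\Psi$. So \eqref{morrey} gives $s|N_m|\le\Psi'$. Since also $s|E_m|\le\Psi$, we obtain
\begin{equation}\label{err}
\int|N_m|+|E_m|\lesssim M,\qquad\int|E_m|\big(|N_l|+|E_l|\big)\lesssim\Psi'M .
\end{equation}
Consider $H=\tilde F_0-|x-a_0|^2/2$. It satisfies $|\nabla H|\le\Psi'$ and
\[
\Hess H=\lambda\tilde g-\Id-\sum_mc_m(N_m-E_m),\qquad c_m(x)=\delta_{m0}-(x-a_0)\cdot A_m .
\]
Up to an error $\Psi$, the $c_m$ are the barycentric coordinates of $x$ in the simplex. Hence $c_m\ge c(n)>0$. Put $N=\sum c_mN_m$. By \eqref{Rm} and the positivity of $\sigma$,
\[
|{\rm Rm}(\tilde g)-R(\tilde g)|\lesssim\sigma(N)+\sum_{m,l}|E_m|\big(|N_l|+|E_l|\big).
\]
Let $\psi$ be a cut-off function equal to $1$ on $B_2(0)$. From \eqref{err}, $|\lambda\tilde g-\Id|\le\Psi$ and $\|\lambda\tilde g-\Id\|_{L^1}\lesssim M$, we get $\int\psi\,\sigma(N)\le\int\psi\,\sigma(\Hess H)+C\Psi'M$. By \eqref{boch},
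\[
\int\psi\,\sigma(\Hess H)\lesssim\int|\nabla H|^2|{\rm Rm}(\tilde g)|+\int|\nabla H||\Hess H|\lesssim\Psi'M .
\]
Together with item i) of Lemma \ref{smooth}, this proves \eqref{step1}.

\textsc{Step 2}. We bound $\mu_s$. Consider all pairs $(y,t)$ with $t\le1/4$ and $\dist(y,o)+\Lambda t\le\Lambda$. They are all $\Psi$-flat. Let $K_j$ be the least constant such that
\[
\mu_s(B_t(y))\le K_jD(y,t)t^{n-2}\qquad\text{for all these pairs and all $s$ with }2\le t/s\le2^j .
\]
It is at most $C(n,j)$. If $t/s$ is large, the last bound in \eqref{pos} and \eqref{step1} give
\[
\mu_s(B_t(y))\lesssim D(y,t)t^{n-2}+(\Psi+s/t)\,\mu_{\Lambda^2s}(B_{5t}(y)).
\]
Cover $B_{5t}(y)$ by $C(n)$ balls of radius $t/2$. For $\delta_0$ small and $j\ge j_0(n)$, we find $K_{j+1}\le\max\{K_{j_0},C+K_j/2\}$. So $K_j\lesssim1$ for all $j$. Hence $M\lesssim D(o,1)$, and the proposition follows from \eqref{step1}.
\end{proof}

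\subsection{Definition of the tensor}

Let $\XX_i\to\XX$ without collapse. We call a sequence of tensor measures $T_i$ on $\XX_i^*$ \emph{admissible} if the following holds. Whenever standard charts of $\XX_i$ converge to a standard chart of $\XX$ at a $\delta$-flat pair $(o,r)$, the components of $T_i$ satisfy
\begin{equation}\label{adm}
\begin{split}
\limsup_i|T_i|(B_{3r}(0))&\lesssim D(o,2r)r^{n-2},\\
\limsup_i\Big|\int\phi\,dT_i-\langle R(g),\phi\rangle\Big|&\le\Psi(\delta)D(o,2r)r^{n-2}\|\phi\|_r .
\end{split}
\end{equation}
By Proposition \ref{cons}, $\bR_{s_i}$ is admissible on the constant sequence $\XX$ whenever $s_i\to0$.

\begin{lem}\label{uniq}
Limit points of any two admissible sequences, taken in a standard chart of $\XX$, agree on $\Xr$.
\end{lem}
\begin{proof}
Let $T,T'$ be the two limits and $x$ the chart. Fix a compact set of regular points and $\eps>0$. For points $y_j$ in a neighbourhood $U$ of this set and for small $r$, the pairs $(y_j,r)$ are as flat as we wish. Moreover, in the standard charts $v_j$ at these pairs, $D(x\circ v_j^{-1})$ oscillates by at most $\eps$. By Lemma \ref{C1}, the same holds for the approximating charts when $i$ is large.

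Let $\psi_j$ be a partition of unity at scale $r$ that is smooth in the chart $x$. Up to a uniform error $C\eps$, it is a function of $v_j$ with $\|\psi_j\|_r\lesssim1$. So \eqref{adm} gives $|(T-T')(\psi_j)|\lesssim\eps D(y_j,2r)r^{n-2}$.

Let $\phi\in C_c(U)$ with $|\phi|\le1$. Multiply by $\phi(y_j)$, sum over $j$, and let $r\to0$. The measures $\mu_{2r}$ are uniformly bounded by Proposition \ref{cons}. Hence $|(T-T')(\phi)|\le C\eps$, with $C$ independent of $\eps$.
\end{proof}

Changes of chart have differentials that are continuous at regular points. So these limits transform as tensors on $\Xr$, and we can give the following definition.

\begin{defn}[Curvature tensor]
On $\Xr$, the tensor measure $\Rm$ is the restriction of any weak limit point of $\bR_s$ as $s\to0$. On $\Xe$ it is $(2\pi-\alpha)\,e\otimes e\,\HH^{n-2}$. It vanishes elsewhere.
\end{defn}

The definition is local. It does not depend on the nets or the charts, by Lemma \ref{uniq}, nor on the choice of $\kappa$, by Lemma \ref{trans}. Item iii) of Theorem \ref{A} follows from \eqref{pos}, and it implies
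\begin{equation}\label{dom}
|\Rm|\lesssim\Sc+C|\kappa|\mass .
\end{equation}
For a $C^2$ metric, use coordinates in which $g=\Id+O(|x|^2)$. Lemmas \ref{lin} and \ref{trans}, with $\eps=s^2$, show that $\mu_s$ is locally bounded and that $\bR_s$ converges to the classical tensor. This is item i).

\begin{prop}\label{reg}
In a standard chart at a $\delta$-flat pair, let $\bR_s\rightharpoonup\bR_0$ and $\mu_s\rightharpoonup\mu$ along a sequence $s\to0$. Then
\begin{equation}\label{R0}
|\bR_0-\Rm|\le\Psi(\delta)\mu,\qquad\mu\lesssim\Sc+C|\kappa|\mass .
\end{equation}
If $\XX_i\to\XX$ without collapse, then the sequence $\Rm_i$ is admissible. In particular its limit points agree with $\Rm$ on $\Xr$.
\end{prop}
\begin{proof}
The first bound needs a proof only on $S$. By Proposition \ref{cons}, \eqref{dens} applies to $\bR_0$ and $\mu$. At $y\in\Xe$ take standard charts at $(y,r)$, with $r\to0$. They converge to a standard chart of the tangent cone. By Proposition \ref{cons}, \eqref{const} and Example \ref{cone}, the density of $\bR_0$ at $y$ is
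\[
2\pi\theta(y)\,e\otimes e+O(\Psi\theta(y)).
\]
Since $|\bR_0|\lesssim\mu$, the density of $\mu$ is $\gtrsim\theta(y)$. This proves the first bound.

For a continuous $\phi\ge0$ with compact support, let $\bar\mu(\phi)=\limsup_{s\to0}\mu_s(\phi)<\infty$. By \eqref{pos} and the first bound,
\[
\bar\mu(\phi)\lesssim(\Sc+C|\kappa|\mass)(\phi)+\Psi\bar\mu(\phi),
\]
and the last term can be absorbed.

Finally, the first bound shows that $\Rm$ satisfies the estimates of Proposition \ref{cons} with $s=0$ on every space. Since $R(g_i)\to R(g)$ in distributions, this gives \eqref{adm}. The last claim is Lemma \ref{uniq}.
\end{proof}

Let $\Sigma$ be a nonnegatively curved surface. By (F4) and Proposition \ref{reg}, the tensor of $\RR^{n-2}\times\Sigma$ is $e\otimes e\;\LL^{n-2}\otimes K_\Sigma$.

\section{The theory near edges}

\subsection{Gauss--Bonnet on the fibres}

Fix a small $\eps>0$. Let $U$ be an open set on which $\theta<\eps$. Let $f^{\pm1},\dots,f^{\pm(n-2)}$ be positive multiples of test functions, up to additive constants. Assume that on $U$ they are $\lambda$-concave, with $\lambda\ge0$, and that
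\begin{equation}\label{str}
|\nabla f^a\cdot\nabla f^b-\delta^{ab}|+|\nabla f^a+\nabla f^{-a}|\le\eps\qquad(a,b>0).
\end{equation}
Put $u=(f^1,\dots,f^{n-2})$ and $\omega=|du|=|df^1\wedge\dots\wedge df^{n-2}|$, and let $\Pi$ be the projection on the two dimensional kernel of the differential of $u$. We set
\[
\bK=\Rm(du,du),\qquad\varsigma=\lambda\mass+\sum_{\pm a}|\Hess f^{\pm a}| .
\]

We call a test function $F=F_\rho$ \emph{transversal} on a set if $|\Pi\nabla F|\ge\frac12\sup_{p\in\supp\rho}\dist(p,\cdot)$ near that set. Such functions exist near every point of $U$. For a transversal $F$ let $\mathsf e=\Pi\nabla F/|\Pi\nabla F|$. This field is in $\mathcal B$ and has small oscillation near each point. Define the vector valued measure
\[
V[F]=\Pi\nabla_{\mathsf e}\mathsf e-\mathsf e\,\tr(\Pi\nabla\mathsf e).
\]
On a smooth manifold, $\dive(\omega V)$ is $\omega$ times the Gauss curvature of the fibres of $u$. This follows from \eqref{boch} for a unit vector field on a surface and from the coarea formula. We therefore put
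\[
\KK(\Phi)=-\int\omega\,d\Phi(V[F])
\]
for compactly supported Lipschitz $\Phi$ with $d\Phi\in\mathcal B$.

Rotating $\mathsf e$ by an angle $\tau\in\mathcal B$ changes this expression by $\pm\int d\Phi\wedge d\tau\wedge du$, which is zero by Stokes' theorem. Locally, the angle between two of our fields has a single valued branch. So a partition of unity defines $\KK$ on $U$, independently of $F$.

For $\beta\in C_c^\infty(\RR^{n-2})$ and $\chi$ with $d\chi\in\mathcal B$, define the \emph{flux}
\[
\FF(\beta,\chi;F)=-\int\beta(u)\,\omega\,d\chi(V[F]).
\]
Here we only require that $\beta(u)\,d\chi$ has compact support in $U$ and that $F$ is transversal there. The flux has the following properties.
\begin{enumerate}[label=(G\arabic*)]
\item If $\beta(u)\chi$ has compact support in $U$ and $F$ is transversal there, then $\KK(\beta(u)\chi)=\FF(\beta,\chi;F)$. Indeed, $V$ is tangent to the fibres.
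\item The flux does not change if $\Pi\nabla F$ is replaced by a field $\Pi\nabla F'$ at an acute angle from it. This is Stokes' theorem again. No orientation is needed, since both the angle and the volume form change sign with it.
\item The flux is continuous under noncollapsed convergence when $\chi$ is a smooth function of converging test functions. This follows from \eqref{weak}.
\item On $\RR^{n-2}\times\Sigma$, let $u$ be the projection. Let $\chi$ be a function of $F$ that decreases from $1$ to $0$, with $F$ transversal wherever $0<\chi<1$. Assume that over a ball containing $\supp\beta$ every fibre meets $\{\chi=1\}$. Then
\[
\FF(\beta,\chi;F)=\int\beta\chi\,d(\LL^{n-2}\otimes K_\Sigma)-2\pi k\int\beta\qquad\text{for an integer }k.
\]
For smooth $\Sigma$ this is the Gauss--Bonnet formula, with $k$ the Euler characteristic of a sublevel set of $F$ in a fibre. The general case follows from (F4) and (G3).
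\end{enumerate}

\begin{lem}\label{neck}
Let $T$ be either $\bK$ or $\frac12\Sc$. For every $\Phi\ge0$ as above,
\[
|T(\Phi)-\KK(\Phi)|\le\Psi(\eps)\KK(\Phi)+C\int(|\nabla\Phi|+\lambda\Phi)\,d\varsigma+C|\kappa|\int\Phi\,d\mass .
\]
\end{lem}
\begin{proof}
We work in a small standard chart at a $2\eps$-flat pair, and write $\Psi=\Psi(\eps)$. Apply Lemma \ref{smooth} to the $f^{\pm a}$ and to a transversal function. We get $\Hess\tilde f^{\pm a}=\lambda\tilde g-N^{\pm a}+E^{\pm a}$.

Put $H=\sum f^{\pm a}$ and $N=\sum N^{\pm a}$. By \eqref{str} and \eqref{morrey}, $|\nabla\tilde H|+s|N|\le\Psi$ for small $s$. Hence $|E^{\pm a}|(|E^{\pm b}|+|N|)\le\Psi\mu_s$. Let $\mathcal E$ denote any quantity of the form
\[
\Psi\mu_s+C|\kappa|+C\lambda(\lambda+|N|).
\]
Let $K(\Pi)$ be the sectional curvature of $\tilde g$ along the fibres of $\tilde u$. For the metric $\tilde g$ we have, pointwise,
\begin{align*}
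\sigma(N)&\le-\dive W(\tilde H)+\mathcal E,\\
|K(\Pi)-\dive(\omega V)|&\le C\sigma(N)+\mathcal E,\\
|\tfrac12{\rm Scal}-K(\Pi)|&\le\sum_{a>0}\Ric(\nabla\tilde f^a,\nabla\tilde f^a)+\mathcal E\le\sum_{a>0}\dive W(\tilde f^a)+C\sigma(N)+\mathcal E .
\end{align*}
The first line is \eqref{boch}. The second is the Gauss equation. The third uses $\sec\tilde g\ge\kappa-\Psi\mu_s$, which holds by \eqref{pos}, and then \eqref{boch}.

Let $s\to0$ along a sequence. The $E^{\pm a}$ tend to zero in $L^1$, and no limit of $|N|$ charges $S$. The same is true for the transversal function and for the functions defining the chart. So \eqref{weak} shows that $\omega V$, $W(\tilde f^a)$ and $W(\tilde H)$ converge to the corresponding measures on $\XX$.

The $df^a$ oscillate by at most $\Psi$ in the chart. So by \eqref{R0} the limits of $K(\Pi)$ and $\frac12{\rm Scal}$ differ from $\bK$ and $\frac12\Sc$ by at most $\Psi\mu$. Put $\mathbf W=\sum_{a>0}W(f^a)-CW(H)$. By \eqref{R0} we obtain, as distributions,
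\[
\pm(T-\KK)\le\Psi\,\Sc+\dive\mathbf W+C\lambda\varsigma+C|\kappa|\mass .
\]
All the terms are independent of the chart, so the inequality holds on $U$. Test it with $\Phi$ and use $|\mathbf W|\lesssim\varsigma$. The case $T=\frac12\Sc$ lets us replace $\Sc(\Phi)$ on the right by a multiple of $\KK(\Phi)$.
\end{proof}

\begin{cor}\label{tube}
There is $\eps_0(n)>0$ with the following property. Let $\XX_i$ collapse to $\XX$, and let $y\in\XX$ have an $(n-1,\eps_0)$-strainer. Then $|\Rm_i|\to0$ near $y$.
\end{cor}
\begin{proof}
Lift the strainer to $\XX_i$. By (F1), $\theta\le\Psi(\eps_0)$ on a ball of fixed radius. Use $n-2$ pairs of the strainer to define $u$, and the last one to define a transversal function $F$. Then $|V[F]|$ is bounded by a fixed multiple of $\varsigma+|\Hess F|$. By \eqref{morrey} these measures are controlled by the volume, which tends to zero. Conclude by Lemma \ref{neck} and \eqref{dom}.
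\end{proof}

\subsection{Noncollapsed products}

A \emph{splitting sequence} consists of pointed spaces $(\XX_i,o_i)$ with $(n-2,o(1))$-strainers at $o_i$, of lengths $\ell_i(1+o(1))$, where $\ell_i\to\infty$ and $\kappa_i\ell_i^2\to0$. It comes with functions $f_i^{\pm a}=(F_\rho-F_\rho(o_i))/\ell_i$, where each $\rho$ is supported within distance $o(\ell_i)$ of a point of the strainer.

A subsequence converges to a product $\RR^{n-2}\times\Sigma$, with $\dim\Sigma\le2$, and $u_i$ converges to the projection. Conversely, every sequence that converges to such a product with $\kappa_i\to0$ can be given this structure. The notion is preserved by blowing up at points at bounded distance from $o_i$.

On bounded sets, \eqref{str} holds with $\eps,\lambda\to0$. So \eqref{morrey} gives
\begin{equation}\label{small}
\varsigma(B_t)\le o(1)\,t^{n-1}\qquad\text{uniformly for }t\le100.
\end{equation}
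Strainer maps are open: $u_i(B_t(z))\supseteq B_{t/2}(u_i(z))$. Hence fibres converge to fibres, at every scale.

\begin{prop}\label{prod}
Let a splitting sequence converge to $\RR^{n-2}\times\Sigma$, with $\dim\Sigma=2$. Then $\bK_i$ and $\frac12\Sc_i$ are locally bounded for large $i$, and both converge weakly to $K=\LL^{n-2}\otimes K_\Sigma$.
\end{prop}
\begin{proof}
Let $T_i$ be either of the two measures, and fix $\zeta>0$. Say that $\Sigma$ is \emph{good} if the following holds for every splitting sequence converging to $\RR^{n-2}\times\Sigma$. The $T_i$ are locally bounded, and their limit points satisfy $|T-K|\le\zeta K$. We must show that every $\Sigma$ is good. Let $C_\vartheta$ be the flat cone of angle $2\pi(1-\vartheta)$.

\textsc{Step 1}. A surface is good if all its singular tangent cones are good. Indeed, Proposition \ref{reg} gives local bounds near regular points, and $T=K$ on the regular set. The singular set is a countable union of planes $\RR^{n-2}\times\{y\}$. At each of their points, diagonal blow-ups of the sequence converge to $\RR^{n-2}\times T_y\Sigma$. This gives a local bound near the point. It also gives the required bound on the density \eqref{dens} of $T$.

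By \eqref{adm} and Example \ref{cone}, there is $\vartheta_0=\vartheta_0(\zeta,n)>0$ such that $C_\vartheta$ is good for $\vartheta\le\vartheta_0$. Fix $\vartheta_1<1$. We shall find $\eta>0$ with the following property: for $\vartheta\in[\vartheta_0,\vartheta_1]$, if $C_{\vartheta'}$ is good for all $\vartheta'\le\vartheta-\eta$, then $C_\vartheta$ is good. The proposition then follows by induction.

Choose $\eps<\vartheta_0/2$ such that $\Psi(\eps)\le\zeta$ in Lemma \ref{neck}. Let a splitting sequence converge to $\RR^{n-2}\times C_\vartheta$, with $o_i$ tending to the axis. We drop the index $i$. The symbol $o(1)$ refers to $i\to\infty$, and is uniform in the parameters $j$ and $s$ introduced below.

\textsc{Step 2}. We decompose the space into slabs. Call a pair $(z,t)$, with $z\in B_{100}(o)$ and $t\in(0,1]$, \emph{pinched} if $\theta(z,t)\ge\vartheta-\eta$. Then $\theta(z,t')\in[\vartheta-\eta,\vartheta+o(1)]$ for bounded $t'\ge t$.

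Rescale at $z$ by any $t'\in[t,100]$. By volume rigidity, for $\eta$ small and $i$ large, the result is as close as we wish to $\RR^{n-2}\times C_\vartheta$, with $z$ close to the axis and $u$ close to the projection. This fixes $\eta<\vartheta_0/4$.

For $\xi\in\RR^{n-2}$ with $|\xi|\le2$, put
\[
r(\xi)=\inf\{t+|u(z)-\xi|:(z,t)\text{ is pinched}\}.
\]
This function is $1$-Lipschitz and $r=o(1)$. Let $Z$ be the set of limits of points $z_k$ with $(z_k,t_k)$ pinched and $t_k\to0$. Then $\theta\ge\vartheta-\eta$ on $Z$, and $\{r=0\}$ is the part of $u(Z)$ in $\{|\xi|\le2\}$.

The map $u|_Z$ is $(1+o(1))$-bi-Lipschitz. Indeed, any blow-up limit is $\RR^{n-2}\times\Sigma$, where $\Sigma$ has total curvature at most $2\pi\vartheta$. Such a surface has at most one point with $\theta\ge\vartheta-\eta$.

Fix $0\le\varphi\in C_c^\infty(B_1(0))$ and a small $s>0$. Write $\varphi=\sum_{j\ge1}\beta_j$, where $\beta_j\ge0$ and
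\[
r_j=\max\{r(\xi_j),s\},\qquad\supp\beta_j\subseteq B_{r_j/10}(\xi_j),\qquad\|\beta_j\|_{r_j}\le C,
\]
and the balls have bounded overlap. Thus $\sum r_j^{n-2}\lesssim1$.

Choose $z_j$ such that $(z_j,2r_j)$ is pinched and $|u(z_j)-\xi_j|\le2r_j$. Put also $z_0=o$ and $r_0=1$. Let $F_j$ be the test function of the normalized volume of $B_{r_j}(z_j)$. Let $\chi_j$ be a fixed decreasing function of $F_j/r_j^2$, equal to $1$ on $B_{10r_j}(z_j)$ and to $0$ outside $B_{20r_j}(z_j)$.

Consider a point of $B_{50}(o)\cap u^{-1}(B_{r_j}(\xi_j))$ at distance $t\ge9r_j$ from $z_j$. At scale $t$ it lies far from the axis of the approximating cone. Therefore
\begin{equation}\label{slab}
\theta<\eps\text{ and $F_j$ is transversal on }\big(B_{50}(o)\cap u^{-1}(B_{r_j}(\xi_j))\big)\setminus B_{9r_j}(z_j).
\end{equation}

\textsc{Step 3}. We sum the curvature over the intermediate scales. Put
\[
\Phi=\varphi(u)\chi_0-\sum_j\beta_j(u)\chi_j=\sum_j\beta_j(u)(\chi_0-\chi_j)\ge0,\qquad m_j=\FF(\beta_j,\chi_j;F_j)+2\pi\int\beta_j .
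\]
By \eqref{slab} we can apply (G1) to the $j$-th term of $\Phi$, with the function $F_j$. On the support of $\beta_j(u)\,d\chi_0$, both $\Pi\nabla F_j$ and $\Pi\nabla F_0$ are almost radial. So (G2) lets us replace $F_j$ by $F_0$ there. By (G3) and (G4),
\begin{equation}\label{sum}
\KK(\Phi)=\FF(\varphi,\chi_0;F_0)-\sum_j\FF(\beta_j,\chi_j;F_j)=2\pi\vartheta\int\varphi-\sum_jm_j+o(1).
\end{equation}
By \eqref{small}, $\int|\nabla\Phi|\,d\varsigma\le o(1)(1+\sum r_j^{n-2})=o(1)$. Lemma \ref{neck} therefore gives
\begin{equation}\label{mid}
|T(\Phi)-\KK(\Phi)|\le\zeta\KK(\Phi)+o(1).
\end{equation}

\textsc{Step 4}. We treat the cores. Rescale any sequence of slabs at $z_j$ by $r_j$. A subsequence converges to some $\RR^{n-2}\times\Sigma$, where $\Sigma$ is close to $C_\vartheta$. The integer in (G4) is $1$ for the cone, hence by continuity it is $1$ for $\Sigma$. So $r_j^{2-n}m_j$ converges to $K(\beta\chi)$, where $\beta,\chi$ are the limits of $\beta_j,\chi_j$.

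Suppose first that $r_j>s$. Then $\theta(z,r_j/2)<\vartheta-\eta$ whenever $u(z)=\xi_j$. Hence $\theta\le\vartheta-\eta$ on $\Sigma$, and $\Sigma$ is good by Step 1. This shows
\begin{equation}\label{bub}
|T(\beta_j(u)\chi_j)-m_j|\le\zeta m_j+o(1)r_j^{n-2}.
\end{equation}

We now consider the slabs with $r_j=s$, and let $s\to0$ with $i$ fixed. The union of their bases shrinks to $u(Z)$. By \eqref{slab}, the functions $\sum_{r_j=s}\beta_j(u)\chi_j$ equal $\varphi(u)$ on $Z$. They tend to $0$ elsewhere.

Let $z\in Z$ with $u(z)\in\supp\beta_j$. Since $\theta(z,t)\to\theta(z)$ as $t\to0$, for small $s$ the surface $\Sigma$ above is close to $C_{\theta(z)}$, with vertex at $z$. Thus $m_j=2\pi\theta(z)\int\beta_j+o(1)r_j^{n-2}$ once $s$ is small, depending on $z$. By Egorov's theorem and the bi-Lipschitz property of $u|_Z$,
\begin{equation}\label{floor}
\limsup_{s\to0}\Big|\sum_{r_j=s}m_j-T(\varphi(u)1_Z)\Big|=o(1).
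\end{equation}

Add \eqref{mid}, \eqref{bub} and \eqref{floor}, and use \eqref{sum}. By \eqref{dom} and Fatou's lemma, $\varphi(u)\chi_0$ is integrable for $|\Rm|$. So we may let $s\to0$ by dominated convergence. We obtain
\[
\Big|T(\varphi(u)\chi_0)-2\pi\vartheta\int\varphi\Big|\le\zeta\,2\pi\vartheta\int\varphi+o(1).
\]
Away from the axis $T_i\to0$, by Proposition \ref{reg}. Since $\varphi$ and the base point on the axis are arbitrary, $C_\vartheta$ is good.
\end{proof}

\subsection{Collapsed products}

\begin{prop}\label{coll}
Let a splitting sequence converge to $\RR^{n-2}\times Y$, with $\dim Y\le1$. Then the $|\Rm_i|$ are locally bounded for large $i$. Every limit point of $\frac12\Sc_i$ has the form $2\pi\LL^{n-2}\otimes\sum_yk_y\delta_y$. If $\dim Y=1$, the sum is over the endpoints of $Y$ and $k_y\in\{0,1\}$. If $Y=\{y\}$, then $k_y\in\{0,1,2\}$.
\end{prop}
\begin{proof}
Put $T=\frac12\Sc$. Over the interior of a one dimensional $Y$ the curvature tends to zero, by Corollary \ref{tube}.

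\textsc{Step 1}. Let $Y=[0,\infty)$, with $o_i$ tending to the boundary. We set up the slabs of the previous proof with a new notion of pinching. Fix a small $\tau>0$. Choose points $q_i$ that go to infinity along $Y$, slowly enough for them to be almost orthogonal to the strainer. Call $(z,t)$ \emph{pinched} if $\theta(z,t)\ge1-\tau$ and $z$ maximizes $\dist(q,\cdot)$ on its fibre in $\bar B_{100}(o)$.

We claim that for every $t'\in[t,100]$ the space rescaled at $z$ by $t'$ is $(\Psi(\tau)+o(1))$-close to a half-space pointed at a boundary point. This is clear for $t'$ bounded away from zero. If it fails, take the largest $t'$ at which the distance from this model equals a small fixed number, and let $\tau\to0$ and $i\to\infty$.

The limit is a collapsed product $\RR^{n-2}\times Y'$. The geodesics to $q$ give a ray in $Y'$. So $Y'$ is a half-line, and $z$ is not its endpoint. Take points of the fibre of $z$ that tend to the endpoint. Geodesics from them to $q$ pass close to $z$, so these points are farther from $q$ than $z$ is. This contradiction proves the claim.

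Define $r$, $Z$, $\beta_j$, $\chi_j$ and $\Phi$ as in Proposition \ref{prod}. By the claim and (F1), \eqref{slab} holds for a small fixed $\eps$. Also $\theta\ge1-\tau$ on $Z$. By the claim, $u|_Z$ is then $(1+\Psi(\tau))$-bi-Lipschitz.

We have $\mass(B_{40r_j}(z_j))\lesssim\tau r_j^n$. So \eqref{morrey} gives
\begin{equation}\label{thin}
|\FF(\beta_j,\chi_j;F_j)|\le C\tau r_j^{n-2},\qquad\FF(\varphi,\chi_0;F_0)=o(1).
\end{equation}
By the first equality in \eqref{sum} and by Lemma \ref{neck}, $|T(\Phi)|\le C\tau+o(1)$.

\textsc{Step 2}. We treat the cores. Let $r_j>s$, and let $z$ maximize $\dist(q,\cdot)$ on the fibre over $\xi_j$. By the claim, $z\in B_{10r_j}(z_j)$. Since $(z,r_j/2)$ is not pinched, $\theta(z,r_j/2)<1-\tau$. Therefore, for $\tau$ fixed, the rescaled slabs converge without collapse to some $\RR^{n-2}\times\Sigma$.

The surface $\Sigma$ has one end. So it is a flat M\"obius band, or a plane of total curvature at least $2\pi(1-\tau)$. Put $k_j=0$ in the first case and $k_j=1$ in the second. The bound \eqref{thin} holds on $\RR^{n-2}\times\Sigma$ for cut-off functions of every larger size. By (G4), their integrals against $K_\Sigma$ stay within $C\tau$ of a single multiple of $2\pi$. Proposition \ref{prod} now gives
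\[
\Big|T(\beta_j(u)\chi_j)-2\pi k_j\int\beta_j\Big|\le(C\tau+o(1))r_j^{n-2}.
\]
The type $k(\xi)\in\{0,1\}$ is defined in this way whenever $r(\xi)>0$. It is locally constant, because neighbouring slabs have the same limit surface.

Suppose that $r$ vanishes somewhere. We show that $k\equiv1$. Otherwise, moving along a segment towards $\{r=0\}$, we find slabs of M\"obius type arbitrarily close to a point of $Z$. Each is close to a smooth flat manifold, so by \cite[\S9]{BGP92} it contains a nonorientable open set. This contradicts (F2).

So $k$ is constant in every case. On $Z$ we have $T(\varphi(u)1_Z)=(2\pi+O(\Psi(\tau)))\int_{u(Z)}\varphi$. Letting $s\to0$ as before, we get
\[
\Big|T(\varphi(u)\chi_0)-2\pi k\int\varphi\Big|\le C\Psi(\tau)+o(1).
\]
Since $\tau$ is arbitrary, every limit point equals $0$ or $2\pi\LL^{n-2}$ on each unit ball of the boundary. This proves the proposition for the half-line.

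For a general one dimensional $Y$, apply this to diagonal blow-ups along $\RR^{n-2}\times\{y\}$, where $y$ is an endpoint. We get local bounds. We also find that the normalized mass of the limit measure in small balls is close to $0$ or $2\pi$. By continuity in the centre and the radius, it is always the same value.

\textsc{Step 3}. Let $Y$ be a point. Let $r(\xi)=o(1)$ be the diameter of the fibre of $u$ over $\xi$ in $B_{100}(o)$. It is positive. Indeed, by (F2) there are points $z'\ne z$ near any $z$ with $|u(z')-u(z)|\le o(1)\dist(z,z')$, and $u$ is open.

Rescaling by $r(\xi)$ gives limits $\RR^{n-2}\times Y'$, where $Y'$ has diameter $1$. In particular $r(\xi')/r(\xi)\to1$ when $|\xi'-\xi|\le Cr(\xi)$. Write $\varphi=\sum\beta_j$ as before, with $r_j=r(\xi_j)$. By Proposition \ref{prod} and Gauss--Bonnet if $\dim Y'=2$, and by the previous steps if $\dim Y'=1$,
\[
T(\beta_j(u))=2\pi k_j\int\beta_j+o(1)r_j^{n-2},\qquad k_j\in\{0,1,2\}.
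\]
Neighbouring slabs have the same limit measure, so all the $k_j$ are equal. Summing over $j$ completes the proof.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{A}]
Items i), ii) and iii) were obtained in the first section.

\textsc{Step 1}. We prove iv). Propositions \ref{prod} and \ref{coll} give, by contradiction, a number $\eps=\eps(n)>0$ with the following property. If $|\kappa|t^2\le\eps$ and $B_t(y)$ is $\eps t$-close to a ball in a space that splits off $\RR^{n-2}$, then $|\Rm|(B_{\sqrt\eps t}(y))\le\eps^{-1}t^{n-2}$.

By scaling and covering, we may take $r=1$ and $|\kappa|\le\eps$. For each point of $\Xr\cup\Xe$ consider the largest dyadic $t\le1$ for which this closeness holds. By (F3), the points of a unit ball with a given $t$ are covered by $Ct^{3-n}$ balls of radius $\sqrt\eps t$ centred among them. So their mass is at most $Ct$. Now sum over $t$.

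\textsc{Step 2}. We prove v). By iv) we may assume that $\Rm_i(dF_i,dF_i')$ converges to a measure $m$, to which \eqref{dens} applies. On $\Xr$ we have $m=\Rm(dF,dF')$, by Proposition \ref{reg} and the continuous convergence of the differentials.

It remains to compute the density of $m$ at $y\in\Xe$. Diagonal blow-ups at $y$ form a splitting sequence that converges to the tangent cone. By Proposition \ref{prod}, both $\tr\Rm_i$ and $\Rm_i(du_i,du_i)$ converge to $(2\pi-\alpha(y))\HH^{n-2}$ on the axis.

Let $q$ be an algebraic curvature tensor with nonnegative sectional curvature, and let $e=e_1\wedge\dots\wedge e_{n-2}$ be a unit vector with $q(e,e)=\tr q$. Then all planes containing some $e_a$ have zero curvature. Nonnegativity and the Bianchi identity imply that the $e_a$ lie in the nullity of $q$. Hence $q=(\tr q)\,e\otimes e$.

By compactness and iii), it follows that $\Rm_i-(\tr\Rm_i)\,du_i\otimes du_i$ tends to zero locally in total variation on the regular sets. On the edge sets the same conclusion is immediate from ii).

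By Lemma \ref{C1}, the derivatives of the components of $F_i$ and $F_i'$ along the strainer converge uniformly to those of $F$ and $F'$ along $L_y$. So the density of $m$ at $y$ is $(2\pi-\alpha)\langle e,dF\rangle\langle e,dF'\rangle$, as required. The same argument applies to $\Sc_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $m$ be a limit point of $\Sc_i$. It is nonnegative, because the volumes tend to zero, and $m(B_r)\lesssim r^{n-2}$. So it does not charge sets of dimension at most $n-3$. This gives i).

Let $\dim\XX=n-2$. Apply Proposition \ref{coll} to diagonal blow-ups. Near regular points, the normalized mass of $m$ in all small balls is then close to $4\pi k$, with $k\in\{0,1,2\}$. At regular points it converges to this value. The integer $k$ is locally constant, and the regular set is connected and has full measure. This gives ii).

Let $\dim\XX=n-1$. By Corollary \ref{tube}, $m$ vanishes on the $(n-1,\eps_0)$-strained points. Up to a set of dimension at most $n-3$, the other points are boundary points whose tangent cone is a half-space \cite{BGP92}. They form a rectifiable set, on which the density of $m$ is $0$ or $4\pi$ by Proposition \ref{coll}. This gives iii).
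\end{proof}

\begin{rem}
Let $\XX$ be compact, and let $\mathcal V$ consist of the finite sums of fields $\phi\,dF\otimes dF'$ with $\phi\in C(\XX)$. With the supremum norm, $\mathcal V$ is a normed $C_{\rm b}(\XX)$-module in the sense of \cite{BG22}. Write $\Rm=q|\Rm|$. By item iv) of Theorem \ref{A}, the formula $\Rm(A)(v)=\int_A\langle q,v\rangle\,d|\Rm|$ defines a local vector measure on $\mathcal V$.\fr
\end{rem}

\subsection{An example: polyhedral approximations}

Convergence of Regge's curvature is proved in \cite{CMS84} for triangulations whose simplices do not degenerate. Under a lower curvature bound, no assumption on the triangulations is needed.

\begin{cor}
Let $\XX_i$ be spaces with curvature $\ge\kappa$, glued from simplices of constant curvature $\kappa$. Assume that they converge to an $n$-dimensional Riemannian manifold $M$. Then, summing over the faces $P$ of codimension two,
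\[
\sum_P(2\pi-\alpha_P)\,e_P\otimes e_P\,\HH^{n-2}|_P\ \rightharpoonup\ ({\rm Rm}_M-\kappa I)\,\mass .
\]
In particular, at every point ${\rm Rm}_M-\kappa I$ is a sum of squares of simple forms.
\end{cor}
\begin{proof}
By items i), ii) and iv) of Theorem \ref{A}, the left hand side is $\Rm_i-\kappa I\mass$. So the convergence follows from item v). The sums of squares of simple forms make up a closed convex cone, which is preserved by weak limits.
\end{proof}

Petrunin \cite{Pet03} found this restriction on $M$ for approximations in the Lipschitz sense. The corollary shows that it holds for Gromov--Hausdorff approximations as well.

\section*{Appendix}

We prove that semiconcavity bounds the measure valued Hessian of the DC calculus.

\begin{thma}
Let the test function $F$ be $\lambda$-concave on an open subset of a standard chart. Then $\Hess F\le\lambda g$ there.
\end{thma}
\begin{proof}
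Let $f$ be linear in the chart and let $w=({\rm lip}\,f)^2$. This function is defined everywhere, is bounded, and is continuous at regular points, where it equals $|\nabla f|^2$. Let $G_t$ be the gradient flow of $F$. It is locally $e^{\lambda t}$-Lipschitz \cite{Pet07}. Hence, almost everywhere,
\[
w+2\nabla f\cdot\nabla(f\circ G_t-f)\le|\nabla(f\circ G_t)|^2\le e^{2\lambda t}\,w\circ G_t .
\]
Integrate this against a smooth $\phi\ge0$ with compact support. Put $\pi_t=((G_t)_*(\phi\mass)-\phi\mass)/t$. We get
\[
-2\int\frac{f\circ G_t-f}{t}\,d\dive(\phi\nabla f)\le\int w\,d\pi_t+2\lambda\int\phi w\,d\mass+o(1).
\]
The measure $\dive(\phi\nabla f)$ does not charge $S$. At regular points the difference quotients converge boundedly to $\nabla F\cdot\nabla f$. So the left hand side tends to $2\int\phi\,\nabla f\cdot D(\nabla F\cdot\nabla f)$.

The measures $\pi_t$ converge to $-\dive(\phi\nabla F)$ in distributions. By Brouwer's theorem, the image of $G_t$ contains a neighbourhood of $\supp\phi$ for small $t$. So the Lipschitz bound gives $\pi_t\ge-C\mass$. Thus the nonnegative measures $\pi_t+C\mass$ converge weakly. Their limit does not charge $S$, which contains the discontinuities of $w$. It follows that $\int w\,d\pi_t\to\int\phi\,\nabla F\cdot Dw$.

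We have shown that
\[
2\Hess F(\nabla f,\nabla f)=2\nabla f\cdot D(\nabla F\cdot\nabla f)-\nabla F\cdot D|\nabla f|^2\le2\lambda|\nabla f|^2\mass .
\]
As $f$ is an arbitrary linear function, this is the claim.
\end{proof}

\end{document}
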